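# Sublinear Common Bits for Every Linear Operator

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the following problem, which goes back to Valiant. Given a matrix $A\in\mathbb F_2^{n\times n}$, compute $r$ "common bits" from $x\in\mathbb F_2^n$ so that each entry of $Ax$ is determined by them and by $t$ fixed bits of $x$. When the common bits are linear, this is matrix rigidity, and almost every matrix needs $r+t=\Omega(n)$. It has been open whether any matrix remains this hard when the common bits are arbitrary. We show that none does: every matrix admits $r,t=O(n^{1-c})$ for an absolute constant $c>0$, and the positions that are read do not depend on the matrix. The result extends to polynomial maps of degree $d$ over any fixed finite field, with exponent $1-\Omega(1/d)$, and to linear maps over the integers.

## 1 Introduction

How much must be computed globally about an input before every output can be computed locally? The *common bits model* makes this question precise. An *$(r,t)$-circuit* for a map $f=(f_1,\dots,f_m)$ of $n$ inputs consists of a function $H$ with values in $\{0,1\}^r$, sets $S_1,\dots,S_m\subseteq[n]$ of size at most $t$, and functions $g_i$ such that
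$$f_i(x)=g_i\big(H(x),\,x_{S_i}\big)\qquad\text{for all }x\text{ and }i.$$
The functions $H$ and $g_i$ are arbitrary. We call $(S_1,\dots,S_m)$ the *wiring*.

Valiant [Val77, Val92] showed that circuits of linear size and logarithmic depth yield $(O(n/\log\log n),n^\varepsilon)$-circuits. The model also describes *systematic data structures* [GM07], which store $x$ with $r$ redundant bits and answer query $i$ with $r+t$ non-adaptive probes.

For $m=n$, two cases are well understood.

- If the map is *arbitrary*, counting shows that almost every $f$ needs $r+t=\Omega(n)$.
- If the map is $x\mapsto Ax$ and the *common bits are linear*, then $A$ is a matrix of rank at most $r$ plus a matrix with at most $t$ nonzero entries per row. Almost every $A$ is *rigid*, and again $r+t=\Omega(n)$. See [DGW19, NR20] for the connection to data structures.

Between these lies the case of a linear map with arbitrary common bits. Counting fails here, since there are only $2^{n^2}$ matrices. Jukna and Schnitger [JS11] conjectured that such circuits can be linearized at little cost, which would make rigid matrices hard for them.

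Lubetzky and Stav [LS09] showed that nonlinearity can help greatly for a *prescribed* wiring. Their map is the identity, however, which is trivial under another wiring. Many structured matrices are now known not to be rigid [AW17, DL19, Alm21], but those constructions are linear and cannot apply to a random matrix. Ko [Ko25] proved lower bounds for random linear maps against nonlinear preprocessing when the number of outputs far exceeds the space. A recent preprint [NG26] reports a separation between general and linear circuits for linear maps.

To our knowledge, the basic question has remained open: *is there any linear operator that needs $r+t=\Omega(n)$?*

**Our results.** The answer is no, by a polynomial margin.

- Every $A\in\mathbb F_2^{n\times n}$ has an $(O(n^{1-c}),O(n^{1-c}))$-circuit, and one wiring serves all matrices. Thus every linear problem with $n$ queries has a systematic data structure with redundancy and probe complexity $O(n^{1-c})$.
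- More generally, every polynomial map $\mathbb F_q^n\to\mathbb F_q^n$ of degree $d$ has a circuit with $r,t=O(d^2n^{1-c/d})$, where the constants depend only on $q$ (Theorem 3.1). This is $o(n)$ for degrees up to a small multiple of $\log n/\log\log n$.
- Linear maps over the integers admit a polynomial saving as well. Hence so do linear maps modulo any number, with an exponent independent of the modulus (Theorem 4.1).

**Open questions.** Our constant $c$ is tiny, and we have not optimized it. It cannot exceed $1/2$ (Lemma 2.2). We do not reach $t=n^\varepsilon$, so Valiant's approach to circuit lower bounds is not ruled out. *Determining the best exponent, and deciding whether $t=n^\varepsilon$ and $r=o(n)$ always suffice, remain open.*

### 1.1 Preliminaries

We use two standard tail bounds. If $Z$ is binomial with mean $\mu$, then
$$\Pr[|Z-\mu|\ge\mu/4]\le2e^{-\mu/48}.\tag{1}$$
If $Z$ is a sum of $s$ independent mean-zero variables in $[-a,a]$, then for $\lambda>0$,
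$$\Pr[Z\ge\lambda]\le e^{-\lambda^2/(2sa^2)}.\tag{2}$$
We also use $\sum_{i\le\lambda k}\binom ki\le(e/\lambda)^{\lambda k}$ for $0<\lambda\le1$. Linear forms are identified with vectors through the standard pairing.

**Definition 1.1.** A *system over the fields $(\mathbb F,\mathbb E)$* consists of an integer $h\ge2$, a finite set $R$ with $|R|\ge3$, a vector $\tau_A\in\mathbb F^h$ and a linear functional $\varphi_A$ on $\mathbb F^h$ for each $A\in R$, and a matrix $L\in\mathbb E^{R\times R}$, such that:

1. $\varphi_A(\tau_A)\ne0$ and $L(A,A)=1$ for all $A$.
2. If $A\ne B$ and $L(A,B)\ne0$, then $\varphi_A(\tau_B)=0$.
3. The ratio $\rho=\operatorname{rank}(L)/|R|$ satisfies $(5h)^{5/4}\rho^{3/4}\le1/e$.

Such systems come from the set systems of Nagy and of Frankl and Wilson [Nag72, FW81]. Playing two characteristics against each other in this way is the idea behind [Alo98] and [LS09]. To our recollection, the system in part (b) below also appears in OpenAI's work on integer multiplication [Ope26].

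**Lemma 1.2.**

(a) For every prime $p$ there is a system over $(\mathbb F_p,\mathbb Q)$ in which $L$ has entries in $\{0,1,\pm1/p\}$.

(b) There is a system over $(\mathbb Q,\mathbb F_2)$ in which $\tau_A$ and $\varphi_A$ are integral and $\varphi_A(\tau_A)=6$.

The proof is in Appendix A. Once a system is fixed, implied constants may depend on it.

## 2 Motivating the construction

We first record what a construction cannot look like. Both lemmas use known arguments, which are given in Appendix A. The first shows that nonlinearity is needed both in computing the common bits and in using them.

**Lemma 2.1** (cf. [Val77, JS11]). For all but a $2^{-n^2/4}$ fraction of $A\in\mathbb F_2^{n\times n}$, there is no $(n/4,n/32)$-circuit for $Ax$ in which either

- $H$ is linear, or
- every output has the form $\langle\lambda_i,H(x)\rangle+g_i'(x_{S_i})$ over $\mathbb F_2$.

The second shows that a polynomial saving is the most one can hope for.

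**Lemma 2.2** (cf. [GM07]). For all but an $o(1)$ fraction of $A\in\mathbb F_2^{n\times n}$, every $(r,t)$-circuit for $Ax$ with $r+1\le n/100$ has $(r+1)t\ge n/4$.

A small example shows how nonlinearity can help. Cut $x$ into $h$ blocks, and index $\binom h3$ of the outputs by triples $A\subseteq[h]$. Suppose output $A$ is handed every sum of blocks whose index set meets $A$ evenly. It then lacks a single bit $y(A)$, which is a linear form in the sum of the three blocks of $A$. Moreover, it can compute $y(B)$ whenever $|A\cap B|\in\{0,2\}$.

Now regard these bits as *integers*. The numbers
$$z(A)=\sum_B(|A\cap B|-1)\,y(B)$$
form a vector in a fixed rational space of dimension at most $h+1$. So $O(h\log h)$ common bits describe all of them. Output $A$ knows every term of $z(A)$ except $2y(A)$, and it recovers its missing bit.

This example has two defects. Each output is handed a $1-1/h$ fraction of all the information in $x$. It is also handed sums of inputs, whereas the model only allows it to read inputs. The next section removes both defects.

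## 3 Main construction and proof intuition

Fix a system and an integer $k\ge1$. A *type* is a tuple $u=(A_1,\dots,A_k)\in R^k$. Put
$$D=h^k,\qquad M=|R|^k,\qquad\eta=e^{-k/(48h)}.$$
Since $\mathbb F^h=\operatorname{span}(\tau_A)\oplus\ker\varphi_A$, each type splits $\mathbb F^D=(\mathbb F^h)^{\otimes k}$ into a direct sum of *components*
$$U_{u,J}=\bigotimes_{l=1}^k\begin{cases}\operatorname{span}(\tau_{A_l})&l\in J,\\ \ker\varphi_{A_l}&l\notin J,\end{cases}\qquad J\subseteq[k].$$

Call $J$ *heavy* if $\big||J|-k/h\big|<k/(4h)$, and *light* otherwise. Let $K_u$ be the sum of the light components of $u$. We have $\dim U_{u,J}=(h-1)^{k-|J|}$, so the dimension is distributed over $|J|$ like a binomial with parameters $k$ and $1/h$. By (1),
$$\dim K_u\le2\eta D.\tag{3}$$

Arrange the input as a matrix $X\in\mathbb F^{D\times n'}$. The *view* of type $u$ lists the inner products of every column of $X$ with a fixed basis of $K_u$. It determines the value of every linear form in $K_u\otimes\mathbb F^{n'}$.

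For a linear map, we give each output a type and split its row into components. The view determines the contribution of the light components. The contributions of the heavy components are moved to the second field $\mathbb E$ and compressed jointly over many outputs. We arrange that whatever interferes with one output lies in that output's own light components, so it can be subtracted. A second, linear set of common bits then lets each output reconstruct its view from few inputs. For a map of degree $d$, each output receives $d$ types, one for each factor of a monomial.

**Theorem 3.1.** For every prime power $q$ there are constants $c,C>0$ with the following property. For all $m\ge n\ge2$ and $d\ge1$ there is a wiring with
$$t\le Cd\,n^{1-c/d}$$
such that every polynomial map $\mathbb F_q^n\to\mathbb F_q^m$ of degree at most $d$ has a circuit with this wiring and
$$r\le Cd^2\,m\,n^{-c/d}.$$

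The circuit is summarized below. The lemmas it uses are proved in Appendices B and C.

> **Algorithm 1: Common bits**
> 1. Arrange $x$, the constant $1$, and padding zeros as a matrix $X$.
> 2. Store the values of the linear forms of Lemma 3.4.
> 3. Split the outputs into groups indexed by $(R^k)^d$. For each group, store the string of Lemma 3.3.

> **Algorithm 2: The output with index $(u^1,\dots,u^d)$**
> 1. Read the columns of $X$ that Lemma 3.4 assigns to $u^1,\dots,u^d$.
> 2. Reconstruct the views of $u^1,\dots,u^d$.
> 3. Use the views to cancel the contributions of the other outputs to the group's string, and return the answer.

### 3.1 Lemmas for the heavy components

The first lemma is the core of the argument. Its proof truncates the expansion of a tensor power, as in the non-rigidity proofs of [AW17, Alm21].

**Lemma 3.2.** There are matrices $Q_J\in\mathbb E^{R^k\times R^k}$, one for each $J\subseteq[k]$, such that:

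1. If $Q_J(u,u')\ne0$, then $U_{u',J}\subseteq K_u$.
2. $\sum_J\operatorname{rank}(I-Q_J)\le\eta M$.

For the system of Lemma 1.2(a), the entries of $Q_J$ are integer multiples of $p^{-k}$ of absolute value at most $2^k$.

To see how this is used, write a vector $y$ of contributions as $y=(I-Q_J)y+Q_Jy$. By item 2, the first summand is cheap to store. By item 1, the entry of the second summand at $u$ can be computed from the view of $u$.

**Lemma 3.3.** Take the system of Lemma 1.2(a). For each $\mathbf u=(u^1,\dots,u^d)\in(R^k)^d$, let $f_{\mathbf u}$ be a homogeneous polynomial of degree $d$ over $\mathbb F_p$ in the entries of $X$. There is a string of $O(d^2k\eta M^d)$ bits, depending on $X$, which together with the views of $u^1,\dots,u^d$ determines $f_{\mathbf u}(X)$, for every $\mathbf u$.

### 3.2 A lemma for the light components

Delivering the views is an instance of coded caching [MN14] with linear functions as demands [WSJTC21]. We use a variant of the geometric construction of Alon, Moitra and Sudakov [AMS12], which was brought to caching in [STD17]. Put
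$$a=\lceil864\,h\ln|R|\rceil,\qquad s=\lceil8\ln M\rceil,\qquad G=\{-a,\dots,a\}^s.$$

**Lemma 3.4.** Suppose the columns of $X$ are indexed by $G\times[n'']$. There are sets $C_u\subseteq G$ with $|C_u|\le2e^{-k/(4a^2)}|G|$, and at most $2\sqrt\eta\,Dn'$ linear forms in $X$, with the following property. For every type $u$, the values of these forms and the columns indexed by $C_u\times[n'']$ determine the view of $u$.

**Combining the lemmas.** The numbers $D$, $|G|$ and $M$ are all $2^{O(k)}$. We can therefore take $k=\Theta((\log n)/d)$ and still have $D|G|\le n$ and $M^d\le n$. Lemmas 3.3 and 3.4 each save a factor $e^{\Omega(k)}=n^{\Omega(1/d)}$, which gives Theorem 3.1. Appendix D contains the calculation.

## 4 Linear maps over the integers

The exponent in Theorem 3.1 deteriorates as the characteristic grows. For linear maps we can avoid this by exchanging the roles of the two fields. The components now live over $\mathbb Q$, and the binary digits of their contributions are compressed over $\mathbb F_2$. Contributions of different components can no longer be added before compression. This causes no harm, because Lemma 3.2 bounds the *sum* of the ranks. The proof is in Appendix E.

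**Theorem 4.1.** There are absolute constants $c,C>0$ with the following property. For all $m\ge n\ge2$ there is a wiring with $t\le Cn^{1-c}$ such that, for every $b\ge1$ and every $A\in\mathbb Z^{m\times n}$ with entries in $[-2^b,2^b]$, the map $x\mapsto Ax$ on integer vectors in $[-2^b,2^b]^n$ has a circuit with this wiring and
$$r\le C(b+\log n)\,m\,n^{-c}.$$

For example, any $n$ threshold functions of $n$ bits with polynomially bounded integer weights have a circuit with $r,t=n^{1-\Omega(1)}$.

## 5 Conclusion

Rigidity characterizes the common bits model when the common bits are linear. We have shown that it does not do so in general. Almost every matrix needs $r+t=\Omega(n)$ with linear common bits, while every matrix admits $r+t=O(n^{1-c})$ with arbitrary ones. The worst-case value of $r+t$ over linear operators now lies between $\Omega(\sqrt n)$ and $O(n^{1-c})$.

## References

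- [Alm21] J. Alman. Kronecker products, low-depth circuits, and matrix rigidity. STOC 2021.
- [Alo98] N. Alon. The Shannon capacity of a union. *Combinatorica*, 1998.
- [AMS12] N. Alon, A. Moitra, B. Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. STOC 2012.
- [AW17] J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
- [DGW19] Z. Dvir, A. Golovnev, O. Weinstein. Static data structure lower bounds imply rigidity. STOC 2019.
- [DL19] Z. Dvir, A. Liu. Fourier and circulant matrices are not rigid. CCC 2019.
- [FW81] P. Frankl, R. M. Wilson. Intersection theorems with geometric consequences. *Combinatorica*, 1981.
- [GM07] A. Gál, P. B. Miltersen. The cell probe complexity of succinct data structures. *Theoret. Comput. Sci.*, 2007.
- [JS11] S. Jukna, G. Schnitger. Min-rank conjecture for log-depth circuits. *J. Comput. Syst. Sci.*, 2011.
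- [Ko25] Y. K. Ko. Lower bounds for linear operators. Preprint, 2025.
- [LS09] E. Lubetzky, U. Stav. Nonlinear index coding outperforming the linear optimum. *IEEE Trans. Inf. Theory*, 2009.
- [MN14] M. A. Maddah-Ali, U. Niesen. Fundamental limits of caching. *IEEE Trans. Inf. Theory*, 2014.
- [Nag72] Z. Nagy. A certain constructive estimate of the Ramsey number. *Matematikai Lapok*, 1972.
- [NG26] Nonlinear gates help compute linear Boolean maps. arXiv:2612.48834.
- [NR20] S. Natarajan Ramamoorthy, C. Rashtchian. Equivalence of systematic linear data structures and matrix rigidity. ITCS 2020.
- [Ope26] OpenAI. Preprint on integer multiplication below $n\log n$, 2026 (cited from memory).
- [STD17] K. Shanmugam, A. M. Tulino, A. G. Dimakis. Coded caching with linear subpacketization is possible using Ruzsa–Szemerédi graphs. ISIT 2017.
- [Val77] L. G. Valiant. Graph-theoretic arguments in low-level complexity. MFCS 1977.
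- [Val92] L. G. Valiant. Why is Boolean complexity theory difficult? In *Boolean Function Complexity*, 1992.
- [WSJTC21] K. Wan, H. Sun, M. Ji, D. Tuninetti, G. Caire. On the optimal load-memory tradeoff of cache-aided scalar linear function retrieval. *IEEE Trans. Inf. Theory*, 2021.

## A Proofs for Sections 1.1 and 2

**Proof of Lemma 1.2.** In both parts we obtain $\rho=O(h^{-2})$ as $h\to\infty$. Then $(5h)^{5/4}\rho^{3/4}=O(h^{-1/4})$, so condition 3 holds for a large enough constant $h$.

(a) Let $R$ consist of the $(p+1)$-element subsets of $[h]$. Let $\tau_A$ be the indicator vector of $A$, and let $\varphi_A(y)=\sum_{j\in A}y_j$. Then $\varphi_A(\tau_B)=|A\cap B|\bmod p$, and in particular $\varphi_A(\tau_A)=1$. Define
$$L(A,B)=\frac1{p!}\prod_{j=1}^{p-1}\big(|A\cap B|-j\big).$$
This equals $1$ if $A=B$, equals $\pm1/p$ if $|A\cap B|\in\{0,p\}$, and vanishes otherwise. So conditions 1 and 2 hold.

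Each row of $L$ is a polynomial of degree at most $p-1$ in the indicator vector of $B$. Hence $\operatorname{rank}L\le\sum_{i<p}\binom hi=O(h^{p-1})$, whereas $|R|=\binom h{p+1}$.

(b) Let $R$ consist of the triples in $[h]$, and let $\tau_A$ be the indicator vector of $A$. Put $\varphi_A(y)=3\sum_{j\in A}y_j-\sum_{j\in[h]}y_j$, so that $\varphi_A(\tau_B)=3(|A\cap B|-1)$. Let $L(A,B)=|A\cap B|\bmod2$. Its diagonal is $1$, and an off-diagonal entry is nonzero only if $|A\cap B|=1$. Its rank is at most $h$, whereas $|R|=\binom h3$. ∎

**Proof of Lemma 2.1.** We show that in either case $A$ is a matrix of rank at most $r$ plus a matrix whose $i$th row is supported on $S_i$.

If $H$ is linear, then $(Ax)_i=0$ whenever $H(x)=0$ and $x_{S_i}=0$. So row $i$ lies in the span of the rows of $H$ and the unit vectors $e_j$, $j\in S_i$. In the second case, comparing the inputs $e_j$ and $0$ gives $A_{ij}=\langle\lambda_i,H(e_j)-H(0)\rangle$ for all $j\notin S_i$.

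There are at most $2^{n^2/2}$ matrices of rank at most $n/4$. There are at most $(32e)^{n^2/32}\le2^{n^2/4}$ matrices with at most $n/32$ nonzero entries per row. So at most $2^{3n^2/4}$ matrices have such a decomposition. ∎

**Proof of Lemma 2.2.** Let $A$ be uniformly random. For fixed $z\ne0$, the vector $Az$ has weight below $n/4$ with probability at most $e^{-n/8}$, by (2). At most $(100e)^{n/100}\le e^{0.06n}$ vectors have weight at most $n/100$. So with probability $1-o(1)$, every such nonzero $z$ has $|Az|\ge n/4$.

Consider the $r+1$ inputs that are read least often. At most $(r+1)t$ outputs read any of them. By the pigeonhole principle, two distinct vectors $x,x'$ supported on these inputs have $H(x)=H(x')$. Then $n/4\le|A(x-x')|\le(r+1)t$. ∎

## B Proofs for Section 3.1

**Proof of Lemma 3.2.** For light $J$, put $Q_J=I$. Item 1 then holds by the definition of $K_u$, and $J$ contributes nothing to item 2.

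Let $\bar L=I-L$, which has zero diagonal. For $E\subseteq[k]$, let $L_E$ be the tensor product that has $L$ in the positions of $E$ and the identity elsewhere. Define $\bar L_E$ in the same way. Expanding $L+\bar L=I$ in each position of $J$ gives
$$I=\sum_{E\subseteq J}L_E\bar L_{J\setminus E}.$$
Put $j=\lfloor3k/(4h)\rfloor$. For heavy $J$, define
$$Q_J=\sum_{E\subseteq J,\ |E|\le j}L_E\bar L_{J\setminus E}.$$
In the system of Lemma 1.2(a), each summand has entries in $p^{-k}\mathbb Z\cap[-1,1]$. This gives the claim about the entries of $Q_J$.

*Item 1.* Let $u=(A_l)$ and $u'=(B_l)$ satisfy $Q_J(u,u')\ne0$. Some summand, with $|E|\le j$, is nonzero at $(u,u')$. Let $J_0=\{l\in J:A_l=B_l\}$. Since $\bar L$ has zero diagonal, $J_0\subseteq E$. Thus $|J_0|\le3k/(4h)$, and $J_0$ is light. Now consider the $l$th factor of $U_{u',J}$.

- If $l\notin J$, then $B_l=A_l$, and the factor is $\ker\varphi_{A_l}$.
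- If $l\in J_0$, the factor is $\operatorname{span}(\tau_{A_l})$.
- If $l\in J\setminus J_0$, then $A_l\ne B_l$ and $L(A_l,B_l)\ne0$. By condition 2 of Definition 1.1, the factor $\operatorname{span}(\tau_{B_l})$ lies in $\ker\varphi_{A_l}$.

Hence $U_{u',J}\subseteq U_{u,J_0}\subseteq K_u$.

*Item 2.* For heavy $J$, the matrix $I-Q_J$ is the sum of the terms with $|E|\ge j+1$. The image of each such term lies in the image of $L_{E'}$ for some $E'\subseteq J$ with $|E'|=j+1$. We have $\operatorname{rank}L_{E'}=\rho^{j+1}M$. Therefore
$$\operatorname{rank}(I-Q_J)\le2^{|J|}\rho^{j+1}M\le2^{5k/(4h)}\rho^{3k/(4h)}M.$$
There are at most $(4eh/5)^{5k/(4h)}$ heavy sets. Since $8e/5\le5$, condition 3 gives
$$\sum_J\operatorname{rank}(I-Q_J)\le\big((5h)^{5/4}\rho^{3/4}\big)^{k/h}M\le e^{-k/h}M\le\eta M.\qquad∎$$

**Proof of Lemma 3.3.** Write $f_{\mathbf u}$ as a sum of ordered products of $d$ linear forms in $X$. Split the $i$th factor of every product according to
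$$\mathbb F_p^D\otimes\mathbb F_p^{n'}=\bigoplus_JU_{u^i,J}\otimes\mathbb F_p^{n'},$$
and expand. This gives $f_{\mathbf u}=\sum_{\mathbf J}f_{\mathbf u,\mathbf J}$, where $\mathbf J=(J_1,\dots,J_d)$. The value $f_{\mathbf u,\mathbf J}(X)$ is determined by the values of the forms in the spaces $U_{u^i,J_i}\otimes\mathbb F_p^{n'}$, $i\in[d]$.

Let $y_{\mathbf J}(\mathbf u)\in\{0,\dots,p-1\}$ be the integer representing $f_{\mathbf u,\mathbf J}(X)$. Put $Q_{\mathbf J}=Q_{J_1}\otimes\dots\otimes Q_{J_d}$, and define the rational vector
$$z=\sum_{\mathbf J}(I-Q_{\mathbf J})\,y_{\mathbf J}.$$
The string will describe $z$.

*Length.* Let $W=\sum_J\operatorname{im}(I-Q_J)\subseteq\mathbb Q^M$. By Lemma 3.2, $\dim W\le\eta M$. The telescoping identity
$$I-Q_{\mathbf J}=\sum_{i=1}^dQ_{J_1}\otimes\dots\otimes Q_{J_{i-1}}\otimes(I-Q_{J_i})\otimes I\otimes\dots\otimes I$$
shows that $z$ lies in
$$\sum_{i=1}^d(\mathbb Q^M)^{\otimes(i-1)}\otimes W\otimes(\mathbb Q^M)^{\otimes(d-i)}.$$
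This space does not depend on $X$ and has dimension at most $d\eta M^d$. So $z$ is determined by a fixed set of at most $d\eta M^d$ of its coordinates.

Every coordinate of $z$ is a multiple of $p^{-kd}$ of absolute value at most $2^{kd}(1+2^{kd}M^d)p$. It therefore takes $O(kd)$ bits, and the string has $O(d^2k\eta M^d)$ bits in total.

*Decoding.* By the definition of $z$,
$$\sum_{\mathbf J}y_{\mathbf J}(\mathbf u)=z(\mathbf u)+\sum_{\mathbf J}\sum_{\mathbf w}Q_{\mathbf J}(\mathbf u,\mathbf w)\,y_{\mathbf J}(\mathbf w).\tag{4}$$
If $Q_{\mathbf J}(\mathbf u,\mathbf w)\ne0$, then $Q_{J_i}(u^i,w^i)\ne0$ for every $i$. Lemma 3.2 then gives $U_{w^i,J_i}\subseteq K_{u^i}$ for every $i$. So the views of $u^1,\dots,u^d$ determine $y_{\mathbf J}(\mathbf w)$.

The right side of (4) is thus determined by the string and the views. The left side is an integer congruent to $f_{\mathbf u}(X)$ modulo $p$. ∎

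## C Proof for Section 3.2

**Proof of Lemma 3.4.** Since $|R|\ge3$, we have $8k\le s\le9k\ln|R|$.

Choose vectors $\sigma_u\in\{\pm1\}^s$, one per type, with $\langle\sigma_u,\sigma_{u'}\rangle\le s/2$ for $u\ne u'$. This can be done greedily: by (2), each chosen vector excludes at most an $e^{-s/8}\le1/M$ fraction of the cube. Put
$$C_u=\{v\in G:\ |\langle\sigma_u,v\rangle|\ge s/4\}.$$
By (2), $|C_u|\le2e^{-s/(32a^2)}|G|\le2e^{-k/(4a^2)}|G|$.

The dimension $\kappa$ of $K_u$ is the same for all $u$. Let $\ell_{u,1},\dots,\ell_{u,\kappa}$ be the fixed basis of $K_u$, and let $X_{v,\nu}$ be the column with index $(v,\nu)$. For $w\in\{-a-1,\dots,a+1\}^s$, $i\in[\kappa]$ and $\nu\in[n'']$, define the linear form
$$Y(w,i,\nu)=\sum_{\substack{u\in R^k,\ v\in G\setminus C_u\\ \sigma_u+v=w}}\langle\ell_{u,i},X_{v,\nu}\rangle.$$

*Number of forms.* We have $(2a+3)^s\le e^{s/a}|G|$, and $s/a\le k/(96h)$ by the choice of $a$. With (3), the number of forms is at most
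$$\eta^{-1/2}|G|\cdot2\eta D\cdot n''=2\sqrt\eta\,Dn'.$$

*Decoding.* Fix a type $u$ and an entry $\langle\ell_{u,i},X_{v,\nu}\rangle$ of its view. If $v\in C_u$, the column is given. Otherwise this entry is one term of $Y(\sigma_u+v,i,\nu)$. Any other term comes from a pair $(u',v')$ with $u'\ne u$ and $v'=v+\sigma_u-\sigma_{u'}$. Then
$$\langle\sigma_u,v'\rangle=\langle\sigma_u,v\rangle+s-\langle\sigma_u,\sigma_{u'}\rangle>-\frac s4+s-\frac s2=\frac s4.$$
So $v'\in C_u$. All the other terms can therefore be computed from the given columns and subtracted. ∎

## D Proof of Theorem 3.1

Suppose first that $q=p$ is prime, and fix the system of Lemma 1.2(a). Put
$$\Lambda=\max\{|R|,\ h(2a+1)^{9\ln|R|}\},\qquad\theta=\frac1{4a^2},\qquad c=\frac\theta{\ln\Lambda},\qquad k=\Big\lfloor\frac{\ln n}{d\ln\Lambda}\Big\rfloor.$$
Then $e^{-\theta k}=O(n^{-c/d})$. If $k=0$, this says that $n=O(n^{1-c/d})$, and every output may read all the inputs. So assume $k\ge1$. By the choice of $k$, we have $M^d\le n$ and $D|G|\le n$. Also $\sqrt\eta\le e^{-\theta k}$, since $\theta\le1/(96h)$.

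Let $n''=\lceil(n+1)/(D|G|)\rceil$ and $n'=|G|n''$, so that $n+1\le Dn'\le3n$. Fill $X$ with the $n$ inputs, one entry equal to $1$, and zeros. Using the entry $1$, write each output as a homogeneous polynomial of degree $d$ in $X$. Split the outputs into $\lceil m/M^d\rceil\le2m/M^d$ groups, padding with zero polynomials, and index each group by $(R^k)^d$.

The output with index $(u^1,\dots,u^d)$ reads the inputs that lie in the columns $(C_{u^1}\cup\dots\cup C_{u^d})\times[n'']$. This wiring does not depend on the map. By Lemma 3.4,
$$t\le d\cdot2e^{-\theta k}\cdot3n=O(d\,n^{1-c/d}).$$

The common bits are those of Algorithm 1. By Lemma 3.4, each output recovers its $d$ views. By Lemma 3.3, it then recovers its value. Since $k\sqrt\eta=O(1)$ and $m\ge n$,
$$r=O(\sqrt\eta\,n)+\frac{2m}{M^d}\cdot O(d^2k\eta M^d)=O(d^2\sqrt\eta\,m)=O(d^2m\,n^{-c/d}).$$

Finally, let $q=p^j$ and fix a basis of $\mathbb F_q$ over $\mathbb F_p$. The given map becomes a map $\mathbb F_p^{jn}\to\mathbb F_p^{jm}$ of degree at most $d$. Apply the prime case. Each original output reads every input symbol that is touched by one of its $j$ coordinates. This changes only the constant $C$. ∎

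## E Proof of Theorem 4.1

Fix the system of Lemma 1.2(b). Choose $c$, $k$, $X$, the groups and the wiring as in Appendix D, with $d=1$. The case $k=0$ is again trivial, and $t=O(n^{1-c})$. Note that $k=O(\log n)$.

*Views.* Fix an integral basis of each $\ker\varphi_A$. Tensor products of these basis vectors and the vectors $\tau_A$ give a basis of $K_u$ with integer entries of size $2^{O(k)}$. Each form of Lemma 3.4 is a sum of at most $M$ inner products of length $D$, so its value is an integer of $O(b+k)$ bits. Storing all these values takes $O((b+\log n)\sqrt\eta\,n)$ bits and gives each output its view.

*Heavy components.* Fix a group, and let $\alpha_u\in\mathbb Z^D\otimes\mathbb Z^{n'}$ be the row of type $u$. Write $\alpha_u=\sum_J\alpha_{u,J}$ with $\alpha_{u,J}\in U_{u,J}\otimes\mathbb Q^{n'}$, and put
$$y_J(u)=6^k\langle\alpha_{u,J},X\rangle.$$
The projection onto $U_{u,J}$ is a tensor product of matrices of the form $\tau_A\varphi_A/6$ and $I-\tau_A\varphi_A/6$. Hence $y_J(u)$ is an integer of absolute value at most $2^{O(k)+2b}n$. Encode it with $w=O(b+\log n)$ bits, and let $y_{J,i}\in\mathbb F_2^{R^k}$ collect the $i$th bits over all types.

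For every $J$ and every $i\in[w]$, store $z_{J,i}=(I-Q_J)y_{J,i}$. This takes $\operatorname{rank}(I-Q_J)$ bits. By Lemma 3.2, the total is at most $w\eta M$ bits per group, and at most $2w\eta m$ bits over all groups. Over $\mathbb F_2$ we have
$$y_{J,i}(u)=z_{J,i}(u)+\sum_{u'}Q_J(u,u')\,y_{J,i}(u').$$
If $Q_J(u,u')\ne0$, then $U_{u',J}\subseteq K_u$. So the view of $u$ determines the integer $y_J(u')$, and hence each of its bits.

The output of type $u$ thus recovers $y_J(u)$ for every $J$, and it returns $6^{-k}\sum_Jy_J(u)=\langle\alpha_u,X\rangle$. In total,
$$r=O\big((b+\log n)\sqrt\eta\,m\big)=O\big((b+\log n)\,m\,n^{-c}\big).\qquad∎$$
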